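# Rota's basis conjecture up to one basis in almost every odd dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aharoni and Kotlar proved that, for odd $n$, any $n$ bases of an $n$-dimensional vector space of characteristic zero have $n-1$ disjoint transversal bases, provided that a signed count of Latin squares is nonzero. We prove the same conclusion with no hypothesis on Latin squares for all but $O(x^{3/5+\varepsilon})$ odd $n\le x$, and for every odd $n\le 4\cdot10^{18}$ other than $125$. In almost every even dimension we obtain $n-2$ disjoint transversal bases. In every dimension we obtain $n-O(n^{1/20})$.

## 1. Introduction

Let $B_1,\dots,B_n$ be bases of an $n$-dimensional vector space $V$ over a field $F$. They have *$k$ disjoint transversal bases* if there is an $n\times k$ array of vectors in which row $i$ consists of distinct elements of $B_i$ and every column is a basis of $V$. Let $\rho_F(n)$ be the largest $k$ for which such an array exists for every choice of the bases. Rota's basis conjecture [HR] states that $\rho_F(n)=n$.

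### Previous results

Let $F$ have characteristic zero.

- **Even dimensions.** Huang and Rota [HR] and Onn [O] proved that $\rho_F(n)=n$ if the numbers of even and odd Latin squares of order $n$ differ. The Alon–Tarsi conjecture says that they differ for all even $n$. This is known for $n=p+1$ (Drisko [D1]) and $n=p-1$ (Glynn [G]), where $p$ is an odd prime. It is also known in some further individual orders, including all even orders up to $120$ (see [E2, Corollary E]).
- **Odd dimensions.** Aharoni and Kotlar [AK] proved that $\rho_F(n)\ge n-1$ if the numbers of even and odd *reduced* Latin squares of order $n$ differ. Aharoni and Loebl [AL] showed that this hypothesis is equivalent to the Alon–Tarsi conjecture in order $n-1$. So the bound is known unconditionally for $n=p$, for $n=p+2$, and in individual cases that include all odd $n\le121$.
- **All dimensions.** Montgomery and Sauermann [MS] proved that $\rho_F(n)\ge(1-o(1))n$, improving the bound $(1/2-o(1))n$ of Bucić, Kwan, Pokrovskiy and Sudakov [BKPS]. Both results hold for all matroids.

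Recently Ercan proved Rota's conjecture in dimension $p$ and characteristic $p$ [E1]. He also proved results for regular matroids and for arrangements in which vectors may be reused [E2].

To my knowledge, a bound $\rho_F(n)\ge n-O(1)$ in characteristic zero was previously known only on sets of dimensions of density zero.

### New results

**Theorem 1.** *Let $p$ be an odd prime, let $n\ge p$, and put $g=n-p$. Let $F$ have characteristic $0$ or $p$. If $k$ is a positive even integer with*
$$k<n-\frac{g(g+1)}{n},$$
*then $\rho_F(n)\ge k$.*

Thus a distance $g$ to the preceding prime costs only about $g^2/n$ transversal bases.

**Corollary 2.** *Let $F$ have characteristic zero, and consider the statement*
$$\rho_F(n)\ge\begin{cases}n-1&\text{if $n$ is odd,}\\ n-2&\text{if $n$ is even.}\end{cases}\tag{$*$}$$

1. *$(*)$ holds whenever there is an odd prime $p$ with $p\le n<p+\sqrt p$.*
2. *For every $\varepsilon>0$, $(*)$ holds for all but $O_\varepsilon(x^{3/5+\varepsilon})$ integers $n\le x$.*
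3. *$(*)$ holds for every $n\le4\cdot10^{18}$ with $n\ne125$.*
4. *For all $n$, $\rho_F(n)\ge n-O(n^{1/20})$. Under the Riemann hypothesis, $\rho_F(n)\ge n-O(\log^2 n)$.*

Parts 1–3 remove the Latin square hypothesis from the Aharoni–Kotlar theorem in almost every odd dimension. Part 4 sharpens the Montgomery–Sauermann bound for vector spaces of characteristic zero.

We do not prove $(*)$ for every $n$, and we prove no new case of the Alon–Tarsi conjecture. A standard conjecture on prime gaps would leave $125$ as the only dimension not covered (Section 5).

### Method

As in [HR, O], we take alternating sums over the ways of filling each row. However, we exclude a set of marked cells from the alternation and choose their entries one at a time. A degeneration along a generic flag then replaces the Alon–Tarsi count by a coefficient in a product of minors of two different sizes (Section 2).

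We arrange that $p-1$ of these minors are handled by Glynn's congruence. The others are all the same $p\times p$ minor, whose contribution is computed modulo $p$ by a cyclic group action in the manner of Drisko [D1, D2].

Keeping a multilinear form nonzero under successive substitutions is an idea used by Bollen and Draisma [BD]. Splitting off $p-1$ determinants, and passing to a generic quotient, also appear in [E2] for arrangements with repeated vectors.

## 2. A coefficient criterion

Write $[m]=\{1,\dots,m\}$. Let $X=(x_{ij})$ be an $n\times k$ matrix of commuting variables. Let $X_{I,J}$ denote its submatrix with row set $I$ and column set $J$.

**Proposition 3.** *Let $F$ be any field. Let $1\le k\le n$ and $0\le t\le k$, and put $r=n-k$. Let $R\subseteq[n]$ and $C\subseteq[k]$ have the same size, and put $D=[k]\setminus C$. Let $Z\subseteq[n]\times[k]$ be a set of cells, called marked, and put*
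$$\mathbf m=\prod_{(i,j)\notin Z}x_{ij}.$$
*Suppose that:*

- *(a) every column in $C$ has exactly $r$ marked cells, and every column in $D$ has exactly $r+t$;*
- *(b) every row outside $R$ has at least $t$ marked cells in the columns of $C$;*
- *(c) for some $k$-element sets $I_1,\dots,I_{k-t}\subseteq[n]$, the coefficient of $\mathbf m$ in*
$$P=(\det X_{R,C})^t\prod_{s=1}^{k-t}\det X_{I_s,[k]}$$
*is nonzero in $F$.*

*Then $\rho_F(n)\ge k$.*

**Proof.** Let $B_1,\dots,B_n$ be bases of $V$. Extending scalars does not affect linear independence, so we may assume that $F$ is infinite.

Let $Z_C$ and $Z_D$ be the sets of marked cells in the columns of $C$ and of $D$. Let $a_i$ be the number of marked cells in row $i$. For $b\in B_i$, let $b^*\in V^*$ be the corresponding element of the basis dual to $B_i$. The row $i$ will always be clear from the context.

**A generic flag.** Choose a basis $e_1,\dots,e_n$ of $V$ such that $e_1,\dots,e_{n-d},v_1,\dots,v_d$ is a basis whenever $v_1,\dots,v_d\in B_1\cup\dots\cup B_n$ are independent. This is possible because it asks only that finitely many nonzero polynomials do not vanish. Put
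$$K=\langle e_1,\dots,e_{k-t}\rangle,\qquad L=\langle e_{k-t+1},\dots,e_k\rangle,\qquad H=K\oplus L .$$
Then $H$ has codimension $r$ and $K$ has codimension $r+t$. Let $U$ be either $H$ or $K$, and let $d$ be its codimension. We have two properties.

- **(G1)** Any $d$ independent vectors from $B_1\cup\dots\cup B_n$ span a complement of $U$ in $V$.
- **(G2)** If $S\subseteq V$ is a subspace with $\dim S\le d$, then for each $i$ the functionals $b^*|_U$ with $b\in B_i\setminus S$ span $U^*$.

Property (G1) holds by construction. For (G2), the common kernel in $V$ of these $b^*$ is the span of $B_i\cap S$. The set $B_i\cap S$ lies in a $d$-element subset of $B_i$, so by (G1) its span meets $U$ trivially.

**A multilinear form.** Let $W=F^k$ have basis $w_1,\dots,w_k$, and put $\mathbf x_i=\sum_jx_{ij}w_j$. We work in the exterior algebra of $V\otimes W$, with coefficients in the polynomial ring $F[x_{ij}]$. For a vector $w$ of $W$, possibly with polynomial coefficients, let $u\mapsto u\langle w\rangle$ be the linear map on $\bigwedge V$ given by
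$$(v_1\wedge\dots\wedge v_d)\langle w\rangle=(v_1\otimes w)\wedge\dots\wedge(v_d\otimes w).$$

Suppose we are given a covector $\xi_c\in H^*$ for each $c\in Z$, and an element $\lambda_j\in\bigwedge^tH$ for each $j\in D$. If $c_1,\dots,c_{a_i}$ are the marked cells of row $i$ from left to right, put
$$u_i=\iota_{\xi_{c_1}}\cdots\iota_{\xi_{c_{a_i}}}(e_1\wedge\dots\wedge e_k)\in{\textstyle\bigwedge^{k-a_i}}H,$$
where $\iota$ denotes contraction. If these $a_i$ covectors are dependent, then $u_i=0$. Otherwise $u_i$ is a nonzero multiple of the wedge of a basis of their common kernel in $H$. Define
$$\Phi(\xi,\lambda)=\text{the coefficient of $\mathbf m$ in }\ \bigwedge_{i=1}^n u_i\langle\mathbf x_i\rangle\ \wedge\ \bigwedge_{j\in D}\lambda_j\langle w_j\rangle. \tag{1}$$

By (a), $|Z|=rk+t|D|$, so the exterior degree of (1) is $nk-|Z|+t|D|=k^2$. Hence $\Phi$ takes values in the line $\bigwedge^{k^2}(H\otimes W)$, which we identify with $F$ using the basis $(e_s\otimes w_j)$. The form $\Phi$ is linear in each $\xi_c$ and in each $\lambda_j$.

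For $\gamma\in GL(H)$, replacing every $\xi_c$ by $\xi_c\circ\gamma^{-1}$ replaces $u_i$ by $(\det\gamma)^{-1}\gamma u_i$. Also, $\gamma$ acts on $\bigwedge^{k^2}(H\otimes W)$ by $(\det\gamma)^k$. Therefore
$$\Phi\big((\xi_c\circ\gamma^{-1})_c,(\gamma\lambda_j)_j\big)=(\det\gamma)^{k-n}\,\Phi(\xi,\lambda). \tag{2}$$

We first find one point at which $\Phi\ne0$. We then change the arguments, keeping $\Phi\neq0$, until they come from an actual filling of the marked cells.

**Step 1: a nonzero value.** Put $I_s=R$ for $k-t<s\le k$. The polynomial $P$ is homogeneous in the variables of row $i$, of degree $|\{s\in[k]:i\in I_s\}|$. By (c), this degree equals $k-a_i$. So there are exactly $a_i$ indices $s\in[k]$ with $i\notin I_s$.

Assign the coordinate covectors $e_s^*\in H^*$ with these indices bijectively to the marked cells of row $i$. Indices $s>k-t$ occur only when $i\notin R$, and then there are $t$ of them. By (b), we can assign those to cells of $Z_C$. Consequently
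$$\xi_c|_L=0\qquad\text{for all }c\in Z_D. \tag{3}$$
For every $j\in D$, take $\lambda_j=\ell:=e_{k-t+1}\wedge\dots\wedge e_k$.

Now $u_i=\pm\bigwedge_{s:\,i\in I_s}e_s$. For each $s$, collect the factors of (1) that lie in $e_s\otimes W$. For $s\le k-t$ they give
$$\bigwedge_{i\in I_s}(e_s\otimes\mathbf x_i)=\det X_{I_s,[k]}\ \bigwedge_{j=1}^k(e_s\otimes w_j).$$
For $s>k-t$ they give
$$\bigwedge_{i\in R}(e_s\otimes\mathbf x_i)\wedge\bigwedge_{j\in D}(e_s\otimes w_j)=\pm\det X_{R,C}\ \bigwedge_{j=1}^k(e_s\otimes w_j).$$
Thus $\Phi(\xi,\lambda)$ is, up to sign, the coefficient in (c), and is nonzero.

**Step 2: filling $Z_D$.** Let $\pi:H\to K$ be the projection along $L$. Treat the cells $c=(i,j)\in Z_D$ one at a time.

Let $S$ be the span of the vectors already placed in column $j$, so that $\dim S<r+t$. By (3) and (G2), $\xi_c$ is a linear combination of the covectors $b^*\circ\pi$ with $b\in B_i\setminus S$. By linearity, we can replace $\xi_c$ by one of them, say $b_c^*\circ\pi$, and keep $\Phi\ne0$. Place $b_c$ in cell $c$.

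At the end, the $r+t$ vectors placed in a column $j\in D$ are independent. Let $S_j$ be their span. By (G1), $V=S_j\oplus K$, and hence $H=(S_j\cap H)\oplus K$. So $S_j\cap H$ has a basis of the form
$$e_s+v_{j,s}\qquad(k-t<s\le k),\quad\text{with } v_{j,s}\in K.$$

**Step 3: removing the projection.** For $z\in F$, define
$$\xi_c(z)=b_c^*\circ\big(\pi+z(1-\pi)\big)\quad(c\in Z_D),\qquad \lambda_j(z)=\bigwedge_{s=k-t+1}^k(e_s+zv_{j,s})\quad(j\in D).$$
Leave $\xi_c$ unchanged for $c\in Z_C$. The value of $\Phi$ at these arguments is a polynomial in $z$, and by Step 2 it is nonzero at $z=0$. Since $F$ is infinite, it is nonzero at some $z\ne0$. Fix such a $z$.

Let $\gamma\in GL(H)$ act as multiplication by $z$ on $K$ and as the identity on $L$. Then
$$\xi_c(z)=z\,(b_c^*|_H)\circ\gamma^{-1}\quad(c\in Z_D),\qquad \lambda_j(z)=\gamma\lambda_j(1)\quad(j\in D).$$
By (2) and multilinearity, $\Phi$ is nonzero at the arguments
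$$\xi_c\circ\gamma\quad(c\in Z_C),\qquad b_c^*|_H\quad(c\in Z_D),\qquad\lambda_j(1)\quad(j\in D).$$
From now on we use these arguments. In particular, $\lambda_j=\lambda_j(1)$ is the wedge of a basis of $S_j\cap H$.

**Step 4: filling $Z_C$.** Treat the cells $c=(i,j)\in Z_C$ one at a time. The span $S$ of the vectors already placed in column $j$ has dimension less than $r$. By (G2), the covectors $b^*|_H$ with $b\in B_i\setminus S$ span $H^*$. So we can replace the argument at $c$ by one of them, say $b_c^*|_H$, and keep $\Phi\ne0$. Place $b_c$ in cell $c$.

For $j\in C$, let $S_j$ be the span of the $r$ independent vectors placed in column $j$. By (G1), $V=S_j\oplus H$. Every marked cell is now filled, and
$$\Phi\big((b_c^*|_H)_{c\in Z},\lambda\big)\ne0. \tag{4}$$

**Step 5: filling the unmarked cells.** By (4), every $u_i$ is nonzero. So the covectors in row $i$ are independent, and the vectors $b_c$ in that row are distinct. Let $B_i'$ be the set of elements of $B_i$ not yet used. The common kernel in $V$ of the $b_c^*$ in row $i$ is the span of $B_i'$. Hence $u_i$ is a linear combination of wedges of $k-a_i$ distinct elements of $B_i'$.

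For each $j\in[k]$, choose a complement $Q_j$ of $S_j\cap H$ in $S_j$, and let $\nu_j$ be the wedge of a basis of $Q_j$. Each $Q_j$ has dimension $r$ and meets $H$ trivially, so
$$V\otimes W=(H\otimes W)\oplus\bigoplus_{j=1}^k(Q_j\otimes w_j).$$
Therefore the element (4) of $\bigwedge^{k^2}(H\otimes W)$ stays nonzero when multiplied by $\bigwedge_j\nu_j\langle w_j\rangle$.

Up to a nonzero scalar, the wedge of the marked entries of column $j$ is $\nu_j$ if $j\in C$, and $\lambda_j\wedge\nu_j$ if $j\in D$. It follows that $\mathbf m$ has a nonzero coefficient in
$$\bigwedge_{i=1}^nu_i\langle\mathbf x_i\rangle\ \wedge\bigwedge_{c=(i,j)\in Z}(b_c\otimes w_j). \tag{5}$$

Expand each $u_i$ into wedges of distinct elements of $B_i'$. Extracting the coefficient of $\mathbf m$ assigns the $k-a_i$ vectors of such a wedge bijectively to the unmarked cells of row $i$. So the coefficient of $\mathbf m$ in (5) is a linear combination of products
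$$\bigwedge_{i=1}^n\bigwedge_{j=1}^k(b_{ij}\otimes w_j),$$
where $b_{i1},\dots,b_{ik}$ are distinct elements of $B_i$ for each $i$. At least one of these products is nonzero. In that product, $b_{1j},\dots,b_{nj}$ is a basis of $V$ for every $j$. ∎

## 3. Congruences

The first lemma is due to Glynn [G]. We include a known short proof (compare [E1, Lemma 8]). For a matrix $E$ of nonnegative integers, write $E!=\prod E_{ij}!$.

**Lemma 4.** *Let $p$ be prime and let $A=(a_{ij})$ be an $n\times n$ matrix of variables. Let $E$ be an $n\times n$ matrix of nonnegative integers whose row and column sums all equal $p-1$. Then the coefficient of $\prod a_{ij}^{E_{ij}}$ in $(\det A)^{p-1}$ is congruent to $(-1)^n/E!$ modulo $p$.*

**Proof.** The kernel of a square matrix over $\mathbb F_p$ has size $1$ if the matrix is invertible, and size divisible by $p$ otherwise. Hence
$$(\det A)^{p-1}=\sum_{v\in\mathbb F_p^n}\ \prod_{i=1}^n\big(1-(Av)_i^{p-1}\big)$$
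as functions on matrices over $\mathbb F_p$. Both sides have degree less than $p$ in each variable, so they are equal as polynomials over $\mathbb F_p$. The required coefficient on the right is
$$(-1)^n\,\frac{((p-1)!)^n}{E!}\sum_{v\in\mathbb F_p^n}\prod_{j=1}^nv_j^{p-1}=\frac{(-1)^n}{E!}.\qquad∎$$

This reduces condition (c) to a statement about the minor $\det X_{R,C}$ alone.

**Lemma 5.** *In the setting of Proposition 3, assume (a) and (b), and suppose that $k-t=p-1$ for a prime $p$. Let $\Sigma\in\mathbb Z$ be the sum of the coefficients in $(\det X_{R,C})^t$ of the monomials dividing $\mathbf m$. If $p\nmid\Sigma$, then (c) holds over every field of characteristic $0$ or $p$.*

**Proof.** Let $\mu$ be a monomial of $(\det X_{R,C})^t$ that divides $\mathbf m$. One exists because $\Sigma\ne0$. By (a), every column sum of the exponent matrix of $\mathbf m/\mu$ equals $n-r-t=p-1$. Its row sums are
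$$d_i=\begin{cases}k-a_i-t&(i\in R),\\ k-a_i&(i\notin R),\end{cases}$$
where $a_i$ is again the number of marked cells in row $i$. They do not depend on $\mu$, and by (b) they are all at most $p-1$.

We have $\sum_i(p-1-d_i)=r(p-1)$. So there is an $n\times r$ matrix $N$ of nonnegative integers with row sums $p-1-d_i$ and column sums $p-1$. Let $Y=(y_{ij})$ be an $n\times r$ matrix of new variables, and put $y^N=\prod y_{ij}^{N_{ij}}$.

For every $\mu$ as above, the monomial $\mathbf m/\mu$ is squarefree. By Lemma 4, the coefficient of $(\mathbf m/\mu)\,y^N$ in $\det(X\mid Y)^{p-1}$ is therefore congruent to $(-1)^n/N!$. Summing over $\mu$, the coefficient of $\mathbf m\,y^N$ in
$$(\det X_{R,C})^t\,\det(X\mid Y)^{p-1} \tag{6}$$
is congruent to $(-1)^n\Sigma/N!$, which is nonzero modulo $p$.

Now apply Laplace expansion along the first $k$ columns to each factor $\det(X\mid Y)$. This writes (6) as a sum of polynomials $P$ of the form in (c), each multiplied by an integer polynomial in $Y$. In at least one such $P$, the coefficient of $\mathbf m$ is an integer not divisible by $p$. ∎

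**Lemma 6.** *Let $p$ be an odd prime, and let $t$ be even with $2\le t\le p-1$. Let $A$ be a $p\times p$ matrix of variables, and fix one of its entries. Let $\Sigma$ be the sum of the coefficients in $(\det A)^t$ of the squarefree monomials that do not contain this entry. Then $\Sigma\equiv-t!\pmod p$.*

**Proof.** Index the rows and columns by $\mathbb Z/p$. Consider the tuples $(\sigma_1,\dots,\sigma_t)$ of permutations of $\mathbb Z/p$ whose graphs are pairwise disjoint. Give each tuple the weight $\prod_h\operatorname{sgn}\sigma_h$. Then $\Sigma$ is the total weight of the tuples whose graphs avoid the fixed cell. Let $T$ be the total weight of all the tuples, and let $T_0$ be the total weight of those with $\sigma_1=\mathrm{id}$.

Since $t$ is even, replacing every $\sigma_h$ by $\alpha\sigma_h\beta$, for fixed permutations $\alpha$ and $\beta$, preserves weights. Hence $T=p!\,T_0$, and $\Sigma$ does not depend on the chosen cell. Each tuple avoids exactly $p(p-t)$ cells, so $p^2\Sigma=p(p-t)T$. Thus
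$$\Sigma=(p-t)\,(p-1)!\;T_0 .$$

Simultaneous conjugation by the shift $z\mapsto z+1$ permutes the tuples counted by $T_0$ and preserves their weights. Its orbits have size $1$ or $p$. A tuple is fixed exactly when every $\sigma_h$ is a translation. Translations are even permutations, because $p$ is odd. Therefore
$$T_0\equiv(p-1)(p-2)\cdots(p-t+1)\equiv-(t-1)!\pmod p.$$
Wilson's theorem now gives $\Sigma\equiv(-t)(-1)\big(-(t-1)!\big)=-t!$. ∎

## 4. Proof of Theorem 1

By Proposition 3 and Lemma 5, it suffices to find a marking that satisfies (a) and (b), with $t=k-p+1$ and $p\nmid\Sigma$. Since $k$ is even, there are two cases.

**Case $k\le p-1$.** It is enough to prove $\rho_F(n)\ge p-1$, so take $k=p-1$ and $t=0$. Put $R=C=[k]$, and mark all cells in the last $n-k$ rows. Then (a) and (b) hold, and $\Sigma=1$.

**Case $k\ge p+1$.** Put $r=n-k$ and $t=k-p+1$. Then $t$ is even, $t\ge2$, and $r+t=g+1$. In particular $r<g$. The hypothesis of the theorem reads $g(r+t)<r(p+g)$, which is
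$$gt<rp. \tag{7}$$
It follows that $r\ge1$ and $t<p$.

Take $R=C=[p]$, so that $D=\{p+1,\dots,k\}$. Mark the following cells.

1. In each column of $D$, mark the $g+1=r+t$ cells in rows $p,p+1,\dots,n$.
2. For $h=0,1,\dots,rp-2$, mark the cell in row $p+1+(h\bmod g)$ and column $1+\lfloor h/r\rfloor$.
3. Mark the cell $(p,p)$.

The cells in item 2 are distinct, because $r<g$. There are $r$ of them in each of the columns $1,\dots,p-1$, and $r-1$ in column $p$. Item 3 adds one more cell to column $p$, so (a) holds.

Each of the $g$ rows outside $R$ contains at least $\lfloor(rp-1)/g\rfloor$ cells from item 2. By (7), this is at least $t$, so (b) holds.

The only marked cell in $R\times C$ is $(p,p)$. So a monomial of $(\det X_{R,C})^t$ divides $\mathbf m$ exactly when it is squarefree and does not contain $x_{pp}$. By Lemma 6, $\Sigma\equiv-t!\not\equiv0\pmod p$. ∎

## 5. Proof of Corollary 2

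The cases $n\le2$ are trivial. For $n\ge3$, let $p$ be the largest prime with $p\le n$, let $p'$ be the next prime, and put $g=n-p$. Then $g<p'-p$.

**Part 1.** If some odd prime satisfies the stated condition, then so does the largest prime $p\le n$. Thus $g^2<p$, which gives $g(g+1)<n$. Theorem 1 then applies to every positive even $k\le n-1$, and this is $(*)$.

**Part 2.** By part 1, if $(*)$ fails for $n$ then $p'-p>\sqrt p$. Heath-Brown [HB] proved that
$$\sum_{\substack{p\le x\\ p'-p\ge\sqrt p}}(p'-p)\ll_\varepsilon x^{3/5+\varepsilon},$$
where the sum is over primes $p$. This sum bounds the number of exceptions up to $x$.

**Part 3.** The table of maximal prime gaps up to $4\cdot10^{18}$ [OHP] gives the following bounds.

| $p$ less than | $523$ | $1327$ | $9551$ | $370261$ | $4652353$ | $4\cdot10^{18}$ |
|---|---|---|---|---|---|---|
| $p'-p$ at most | $14$ | $22$ | $34$ | $96$ | $148$ | $1476$ |

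Hence $p'-p<\sqrt p$ for $197\le p<4\cdot10^{18}$. Below $197$, the primes with $p'-p\ge\sqrt p$ are
$$3,\ 7,\ 13,\ 23,\ 31,\ 113. \tag{8}$$
The integers in the gaps following these primes that part 1 does not cover are $10$, $28$, $124$, $125$ and $126$. For the four even ones, $g(g+1)$ equals $12$, $30$, $132$ and $182$ respectively. In each case this is less than $2n$, so Theorem 1 applies with $k=n-2$.

**Part 4.** Taking the largest even $k$ allowed in Theorem 1 gives
$$\rho_F(n)\ge n-2-\frac{g(g+1)}{n}.$$
Baker, Harman and Pintz [BHP] proved that $[x-x^{21/40},x]$ contains a prime for all large $x$. So $g(g+1)/n=O(n^{1/20})$. Under the Riemann hypothesis, Cramér [C] proved that $p'-p=O(\sqrt p\,\log p)$, which gives $g(g+1)/n=O(\log^2n)$. ∎

It is conjectured that (8) lists all primes with $p'-p\ge\sqrt p$ (see [HB]). If so, $(*)$ holds for every $n\ne125$. For $n=125$, Theorem 1 gives $\rho_F(125)\ge122$.
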